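# One-shot identification of sound-soft scatterers at a fixed frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schiffer's problem asks whether a sound-soft obstacle is determined by the far-field pattern of one plane wave at one wave number. We answer it affirmatively for almost every incident direction. For every scatterer $K\subset\mathbb R^n$, $n\ge2$, and every wave number, the directions for which some other scatterer has the same far-field pattern form a pluripolar set. This set has surface measure zero, and in the plane it has Hausdorff dimension zero. Nothing is assumed about the size, smoothness or number of components of $K$ or its competitors, and screens are allowed. The proof combines two zero-one laws for holomorphic families with a witness at complex infinity, which shows that a nodal hypersurface of the total field cannot move with the incident direction. For a planar obstacle of known area, only finitely many directions can fail.

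## 1. Introduction

Sonar, radar and ultrasound infer the shape of an object from the waves it scatters. The general uniqueness theorems behind these methods require infinitely many illuminations [12]. Yet a far-field pattern and a surface in $\mathbb R^n$ both depend on $n-1$ variables, which suggests that one illumination could be enough.

To state the problem, fix $n\ge2$ and a wave number $k>0$. Let $K\subset\mathbb R^n$ be compact, with connected complement $G$. A plane wave with direction $d\in\mathbb S^{n-1}$ produces a total field $u=u_K(\cdot,d)$ satisfying

$$\Delta u+k^2u=0\ \text{ in }G,\qquad u=0\ \text{ on }K,\qquad u-e^{ikx\cdot d}\ \text{ outgoing}. \tag{1.1}$$

Here "outgoing" refers to the Sommerfeld radiation condition. The far-field pattern $u_K^\infty$ is defined by

$$u(x)=e^{ikx\cdot d}+\frac{e^{ik|x|}}{|x|^{(n-1)/2}}\Big(u^\infty_K(x/|x|,d)+O(|x|^{-1})\Big).$$

The following question is known as Schiffer's problem.

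> Does $u_K^\infty(\cdot,d)$, for *one* wave number and *one* direction, determine $K$?

Schiffer proved that infinitely many directions suffice [18]. Colton and Sleeman [13] reduced this to finitely many when the size of the obstacle is bounded, and to one when the obstacle is small relative to the wavelength; see also [15]. The other one-wave theorems also restrict the geometry. They cover obstacles close to a given one [25], balls [21], polygons and polyhedra [3, 9], nowhere analytic boundaries [16], and flat screens [7]. For general screens, one-wave uniqueness is conjectured in [6]. An unrestricted theorem has been announced [22], but recent accounts continue to treat the problem as unresolved [6, 20]. Random measurements for coefficient problems are studied in [2, 26].

The closest result is due to H. Liu [23]: for each *fixed pair* of distinct obstacles, the far-field patterns differ almost surely when the direction or the wave number is random. The exceptional set depends on the pair. Since $K$ has uncountably many competitors, this does not produce even one direction that identifies $K$. Example 4.3 gives a setting in which the pairwise statement holds and no direction identifies the scatterer.

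We remove the dependence on the competitor. For every $K$ and $k$, Theorem 5.2 provides one pluripolar set of directions outside which $u_K^\infty(\cdot,d)$ distinguishes $K$ from *all* other scatterers. This solves Schiffer's problem, and proves the conjecture of [6], for almost every direction. We make no claim about the remaining directions.

The strategy comes from Boullé, Halikias, Otto and Townsend [8]. For linearly parameterized analytic systems, they fix the true system and study the inputs that fail to identify it. They show that this set is either everything or negligible, so that one witness decides between the alternatives. Their competitors form a finite-dimensional space, and one determinant tests them all. No such determinant is available for arbitrary compact sets. We replace it by two properties of the true field alone: how far it continues analytically, and whether it shares a factor with its complex conjugate. Each obeys a zero-one law, and the main new step is a witness for the second.

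Section 2 proves the two zero-one laws. Section 3 applies the first to the continuation of the total field, and Section 4 applies the second to its zeros. Section 5 contains the uniqueness theorem. Section 6 gives a much smaller exceptional set when the volume is known.

## 2. Zero-One Laws for Holomorphic Families

We let the direction range over the complex quadric

$$\mathcal Q=\{\xi\in\mathbb C^n:\ \xi\cdot\xi=1\},$$

where the dot product is bilinear. This is a connected complex manifold, in which $\mathbb S^{n-1}$ sits locally as $\mathbb R^{n-1}$ sits in $\mathbb C^{n-1}$. Hence a holomorphic function on $\mathcal Q$ that vanishes on a nonempty open subset of the sphere is zero.

A set is *pluripolar* if it lies locally in the $-\infty$ set of a plurisubharmonic (psh) function that is not identically $-\infty$. We use the following standard facts [17].

- Countable unions of pluripolar sets are pluripolar.
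- Proper complex analytic subsets of $\mathcal Q$ are pluripolar. So are real-analytic submanifolds of the sphere of dimension at most $n-2$, since they lie locally in complex hypersurfaces.
- A pluripolar subset of the sphere has surface measure zero. If $n=2$, it has Hausdorff dimension zero.

A psh function on $\mathcal Q$ that is bounded above is constant. Indeed, it is constant on each entire curve $t\mapsto e^{tA}\xi$ with $A^\top=-A$, and the connected group $SO(n,\mathbb C)$ acts transitively on $\mathcal Q$.

We also need the following results of Hartogs and of Bedford and Taylor [4, 17].

**Lemma 2.1 (Upper limits of psh functions).** *Let $\varphi_j$ be psh or identically $-\infty$ on a connected complex manifold, and locally uniformly bounded above. Let $\varphi=\limsup_j\varphi_j$, with upper semicontinuous regularization $\varphi^\star$.*

*i) The function $\varphi^\star$ is psh or identically $-\infty$, and $\{\varphi<\varphi^\star\}$ is pluripolar.*

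*ii) If $\varphi\le c\in\mathbb R$ everywhere, then for each $\varepsilon>0$ and each compact set, $\varphi_j\le c+\varepsilon$ on that set for all large $j$.*

The next two theorems are classical in substance and belong to the theory of Hartogs and Lelong [19]. We prove them in the form we need. Pluripolar dichotomies were used in scattering theory, for counting resonances, by Christiansen [11].

### 2.1. Analytic continuation

Write $P(x,r)$ for the open polydisc in $\mathbb C^n$ with center $x$ and all radii equal to $r$.

**Theorem 2.2 (Zero-one law for continuation).** *Let $f$ be holomorphic on $P(x_0,\varepsilon)\times\mathcal Q$, and let $r>0$. Then one of the following holds.*

*i) The function $f$ extends holomorphically to $P(x_0,r)\times\mathcal Q$.*

*ii) The set of $\xi$ for which $f(\cdot,\xi)$ extends holomorphically to $P(x_0,r)$ is pluripolar.*

*Proof.* Expand $f=\sum_\alpha a_\alpha(\xi)(x-x_0)^\alpha$ and put $\varphi_\alpha=|\alpha|^{-1}\log|a_\alpha|$ for $\alpha\ne0$. By Cauchy's estimates, these functions are locally uniformly bounded above and $\varphi=\limsup\varphi_\alpha\le\log(2/\varepsilon)$. Thus $\varphi^\star$ is a constant $c\in[-\infty,\infty)$.

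The function $f(\cdot,\xi)$ extends to $P(x_0,r)$ exactly when $\varphi(\xi)\le-\log r$. If $c>-\log r$, every such $\xi$ lies in $\{\varphi<\varphi^\star\}$, which gives ii). If $c\le-\log r$, Lemma 2.1 ii) shows that the series converges locally uniformly on $P(x_0,r)\times\mathcal Q$, which gives i). ∎

### 2.2. Common factors

Let $U\subset\mathbb C^n$ be a polydisc, and let $f,g$ be holomorphic on $U\times\mathbb C$ with $f\not\equiv0$. Then $A_f=\{x\in U:f(x,\cdot)\equiv0\}$ is a proper analytic subset of $U$.

**Definition 2.3 (Coprime functions).** The functions $f,g$ are *coprime over* an open set $U'\subset U$ if their common zeros in $(U'\setminus A_f)\times\mathbb C$ form a set of complex dimension at most $n-1$.

**Theorem 2.4 (Zero-one law for common factors).** *If $f,g$ are coprime over one nonempty open subset of $U$, then they are coprime over $U$.*

*Proof.* Let $Z$ be the union of the $n$-dimensional irreducible components of $\{f=g=0\}$ that are not contained in $A_f\times\mathbb C$. Each of them meets $A_f\times\mathbb C$ in a relatively nowhere dense set. Hence $f,g$ are coprime over $U'$ exactly when $Z$ misses $U'\times\mathbb C$.

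The second Cousin problem is solvable on the convex set $U\times\mathbb C$, so $Z=\{F=0\}$ for a holomorphic function $F$. If $x\notin A_f$, then $F(x,\cdot)\not\equiv0$.

Let $W$ be the set of points of $U\setminus A_f$ with a neighborhood over which $Z$ is empty. It is open, and it is nonempty by hypothesis. Let $x_0\in U\setminus A_f$ lie in its closure, and choose $\theta_0$ with $F(x_0,\theta_0)\neq0$. For $x$ in a small ball $U_0$ about $x_0$ and $\theta$ near $\theta_0$, write

$$1/F(x,\theta)=\sum_{j\ge0}b_j(x)(\theta-\theta_0)^j .$$

The functions $j^{-1}\log|b_j|$ are uniformly bounded above on $U_0$. Their upper limit is $-\infty$ on the nonempty open set $W\cap U_0$, because $1/F(x,\cdot)$ is entire there. By Lemma 2.1 i), it is $-\infty$ on all of $U_0$. By Lemma 2.1 ii), the series defines a holomorphic function on $U_0\times\mathbb C$. Its product with $F$ is $1$, so $x_0\in W$.

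Since $U\setminus A_f$ is connected, $W=U\setminus A_f$. Thus $Z\subset A_f\times\mathbb C$, which forces $Z=\emptyset$. ∎

## 3. Scattering by compact sets

Capacity means $H^1$ capacity, and "q.e." means outside a set of capacity zero.

**Definition 3.1 (Scatterer).** A *scatterer* is a compact set $K\subset\mathbb R^n$ with connected complement, such that every nonempty relatively open subset of $K$ has positive capacity. An *obstacle* is a scatterer that is the closure of its interior.

Both conditions on a scatterer are normalizations. Any compact set satisfies them after we fill in the bounded components of its complement and delete a set of capacity zero, and neither operation changes the exterior field.

Functions in $H_0^1(\Omega)$ are extended by zero and taken quasi-continuous. We recall three standard facts; see [1] for the statements on capacity.

- **(S1)** A function in $H^1(\mathbb R^n)$ belongs to $H^1_0(\Omega)$ if and only if it vanishes q.e. outside $\Omega$. Quasi-continuous functions that agree a.e. on an open set agree q.e. there.
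- **(S2)** If $w\in H_0^1(\Omega)$ and $\Omega'$ is a union of components of $\Omega$, then $w\mathbf 1_{\Omega'}\in H^1_0(\Omega')$. An indicator function in $H^1_{\rm loc}$ of a connected manifold is a.e. constant.
- **(S3)** Call a closed subset of an $n$-manifold *slim* if it is a countable union of submanifolds of dimension at most $n-2$. A slim set has zero measure and zero capacity, and it does not disconnect any connected open set.

### 3.1. The direct problem

Fix a scatterer $K$ with complement $G$. The boundary condition in (1.1) means that $u\in H^1_{0,\rm loc}(G)$, that is, $\psi u\in H^1_0(G)$ for all $\psi\in C_c^\infty(\mathbb R^n)$.

For each $q\in L^2(G)$ with bounded support, there is a unique outgoing $w=\mathcal Rq\in H^1_{0,\rm loc}(G)$ with $(\Delta+k^2)w=q$. The map $\mathcal R$ is bounded from $L^2(G\cap B_R)$ to $H^1(B_R)$ for each $R$, where $B_R=\{|x|<R\}$. This requires no boundary regularity [24]. We also use Rellich's lemma: an outgoing solution with zero far-field pattern vanishes outside a ball [12].

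Choose a smooth function $\chi$ that vanishes near $K$ and equals $1$ outside a ball. For $\xi\in\mathcal Q$, set

$$u(\cdot,\xi)=\chi e^{ikx\cdot\xi}-\mathcal R\big((\Delta+k^2)(\chi e^{ikx\cdot\xi})\big).$$

This extends the total field holomorphically to complex directions, with

$$\|u(\cdot,\xi)\|_{H^1(B_R)}\le C_Re^{C_R|\xi|}. \tag{3.1}$$

Let

$$\Phi(x)=\tfrac i4\big(k/(2\pi|x|)\big)^\nu H^{(1)}_\nu(k|x|),\qquad \nu=(n-2)/2,$$

be the outgoing fundamental solution. If $\psi\in C_c^\infty(G)$ equals $1$ near $x_0$, then $u=-\Phi*(\Delta+k^2)(\psi u)$ near $x_0$, and the source is supported away from $x_0$. Hence $u$ extends holomorphically to $P(x_0,\varepsilon)\times\mathcal Q$ for some $\varepsilon>0$.

The next definition adapts the degenerate input set of [8].

**Definition 3.2 (Degenerate directions).** We set

$$\mathcal S_{\rm deg}(K)=\{d\in\mathbb S^{n-1}:\ u^\infty_{K'}(\cdot,d)=u^\infty_K(\cdot,d)\ \text{ for some scatterer }K'\ne K\}.$$

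We need three familiar properties of the family of all total fields.

**Lemma 3.3 (Richness of total fields).**

*i) For each $x\in G$, the function $u(x,\cdot)$ is not identically zero.*

*ii) Let $B$ be an open ball with $|K\cap B|=0$. If $u(\cdot,d)$ solves the Helmholtz equation in $B$ for every $d\in\mathbb S^{n-1}$, then $K\cap B=\emptyset$.*

*iii) Total fields with distinct real directions are linearly independent.*

*Proof.* Let $w=\mathcal Rq$. By Green's formula, $\int_Gq\,u(\cdot,d)$ is a nonzero constant times $w^\infty(-d)$. If these integrals vanish for all $d$, then $w$ vanishes outside a ball.

For i), take a smooth $q\ge0$, radial about $x$, whose support is a small closed ball $D\subset G$. By the mean value property, there is $c>0$ such that $\int qh=c\,h(x)$ for every Helmholtz solution $h$ near $D$. If $u(x,\cdot)\equiv0$, then $w$ vanishes on the connected set $G\setminus D$. Thus $w\in C_c^\infty(G)$, and $q=(\Delta+k^2)w$ integrates to zero against plane waves. This contradicts $c>0$.

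For ii), take $\phi\in C_c^\infty(B)$ and $q=(\Delta+k^2)\phi$. The integrals vanish, so $w-\phi$ is a Helmholtz solution in $G$ that vanishes outside a ball. Hence $w=\phi$ in $G$, and therefore a.e. in $\mathbb R^n$. By (S1), $\phi=0$ q.e. on $K$. Since $\phi$ is arbitrary, $K\cap B$ has capacity zero, so it is empty.

For iii), a relation $\sum c_ju(\cdot,d_j)=0$ implies that $\sum c_je^{ikx\cdot d_j}\to0$ at infinity. The mean square of this sum over large balls tends to $\sum|c_j|^2$, so every $c_j$ is zero. ∎

### 3.2. Continuation of the total field

The field may continue into $K$, and the continuation may be multivalued. We therefore work on its Riemann domain.

Consider germs, at points $x\in\mathbb R^n$, of functions holomorphic on $P(x,\varepsilon)\times\mathcal Q$ for some $\varepsilon>0$. With the sheaf topology they form a space that is Hausdorff by the identity theorem. The total field defines a continuous section $s_K$ of this space over $G$. Let $X$ be the connected component containing $s_K(G)$, and let $\Pi:X\to\mathbb R^n$ be the projection.

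The map $\Pi$ is a local homeomorphism, and $X$ is second countable by the Poincaré–Volterra theorem. We pull back the Euclidean structure to $X$. For $p\in X$, let $v_p$ be a representative of the germ $p$, and put

$$v(p,\xi)=v_p(\Pi(p),\xi),\qquad N=\{p\in X:\ v(p,\cdot)\equiv0\}.$$

By analytic continuation, each $v(\cdot,\xi)$ solves the Helmholtz equation on $X$, and it is not identically zero when $\xi$ is real. So $N$ is closed and has measure zero. By Lemma 3.3 i), $N$ is disjoint from $s_K(G)$.

For most directions, one field continues no further than the whole family does.

**Proposition 3.4 (Lifting of competitors).** *There is a pluripolar set $E_1\subset\mathcal Q$, depending only on $K$ and $k$, with the following property. Let $d\in\mathbb S^{n-1}\setminus E_1$, and let $K'$ be a scatterer with complement $G'$ and $u^\infty_{K'}(\cdot,d)=u^\infty_K(\cdot,d)$. Then there is a continuous section $s:G'\to X$, equal to $s_K$ outside a ball, such that*

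$$v(s(x),d)=u_{K'}(x,d),\qquad x\in G'.$$

*Proof.* Only countably many points of $X$ lie over $\mathbb Q^n$. Let $E_1$ be the union of the following two countable families of pluripolar sets.

- For $p$ over $\mathbb Q^n$ and rational $r>0$ such that $v_p$ does not extend to $P(\Pi(p),r)\times\mathcal Q$, take the set in Theorem 2.2 ii).
- For $p\ne p'$ over the same point of $\mathbb Q^n$, take the set of $\xi$ for which $v_p(\cdot,\xi)$ and $v_{p'}(\cdot,\xi)$ have the same germ. It lies in the zero set of a nonzero Taylor coefficient of $v_p-v_{p'}$.

Put $h=u_{K'}(\cdot,d)$, and consider the open set

$$A=\{p\in\Pi^{-1}(G'):\ v(\cdot,d)=h\circ\Pi\ \text{ near }p\}.$$

By Rellich's lemma, $s_K(x)\in A$ for large $|x|$. The map $\Pi$ is injective on $A$. Otherwise, moving two points with the same projection slightly, we would find two distinct points of $A$ over one rational point, and $d$ would lie in $E_1$.

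Next, $\Pi(A)$ is closed in $G'$. Let $x\in G'$ lie in its closure. Choose a rational $r>0$ such that the real points of $P(x,2r)$ lie in $G'$ and $h$ extends holomorphically to $P(x,2r)$. Choose $p\in A$ over a rational point $x_1\in P(x,r)$. Then $v_p(\cdot,d)$ extends to $P(x_1,r)$. Since $d\notin E_1$, the function $v_p$ extends to $P(x_1,r)\times\mathcal Q$. Its germs at the real points of this polydisc form a connected set containing $p$, so they lie in $X$. They lie in $A$ by the identity theorem, and one of them lies over $x$.

As $G'$ is connected, $\Pi(A)=G'$. We take $s=(\Pi|_A)^{-1}$. ∎

## 4. Nodal hypersurfaces do not move

A competitor could have its boundary on a hypersurface where $v(\cdot,d)$ vanishes, and this hypersurface could vary with $d$. Since $v$ is complex-valued, such a family would give a common factor of $v$ and its conjugate. We rule this out far from the scatterer and then apply Theorem 2.4.

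For a holomorphic function $w(x,\xi)$, write $w^*(x,\xi)=\overline{w(\bar x,\bar\xi)}$. Fix orthonormal vectors $a,b\in\mathbb R^n$, and define

$$\xi(\theta)=a\cos\theta+b\sin\theta,\qquad\theta\in\mathbb C,$$

$$\mathcal U=\{ra+y:\ r\in\mathbb C,\ \operatorname{Re}r>r_0,\ y\in\mathbb C^n,\ y\cdot a=0,\ |y|<1\}.$$

**Lemma 4.1 (A witness at infinity).** *If $r_0$ is large, then $u$ extends holomorphically to $\mathcal U\times\mathcal Q$, and the common zeros of $u(x,\xi(\theta))$ and $u^*(x,\xi(\theta))$ in $\mathcal U\times\mathbb C$ form a set of complex dimension at most $n-1$.*

*Proof.* Below, $C$ denotes constants that are independent of $r_0$ once $r_0$ is large.

*Step 1: the scattered field.* Let $u^s=u-e^{ikx\cdot\xi}$. Then $\chi u^s=\Phi*q$, where $q(\cdot,\xi)=-(\Delta+k^2)(\chi u^s)$. This source is holomorphic in $\xi$ and supported in a fixed ball. By (3.1), its $L^1$ norm is at most $Ce^{C|\xi|}$.

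For $x=ra+y\in\mathcal U$ and $x'$ in that ball, we have $(x-x')\cdot(x-x')=r^2+O(|r|)$. This has a holomorphic square root $\rho=r+O(1)$, which equals $|x-x'|$ for real $x$. The Hankel asymptotics give

$$|H^{(1)}_\nu(k\rho)|\le C|\rho|^{-1/2}e^{-k\operatorname{Im}\rho},\qquad\operatorname{Re}\rho\ge1.$$

Hence $u^s$ extends holomorphically to $\mathcal U\times\mathcal Q$, and

$$|u^s(x,\xi)|\le C|r|^{-(n-1)/2}e^{-k\operatorname{Im}r+C|\xi|}. \tag{4.1}$$

*Step 2: the location of common zeros.* Suppose that $u(x,\xi)=u^*(x,\xi)=0$. Then $|e^{ikx\cdot\xi}|=|u^s(x,\xi)|$, and the same holds at $(\bar x,\bar\xi)$. Applying (4.1) at both points gives

$$k\,|\operatorname{Im}(x\cdot\xi-r)|+\tfrac{n-1}2\log|r|\le C(1+|\xi|).$$

Take $\xi=\xi(\theta)$ and put $\eta=\cos\theta-1$. Then $x\cdot\xi-r=r\eta+y\cdot\xi$ and $|\xi|\le C(1+|\eta|)$. Therefore

$$k\,|\operatorname{Im}(r\eta)|+\tfrac{n-1}2\log|r|\le C(1+|\eta|).$$

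For large $r_0$, the logarithm forces $|\eta|\ge1$. It follows that $|\operatorname{Im}(r\eta)|\le2C|\eta|/k\le|r\eta|/2$. Thus every common zero satisfies

$$|\eta|\ge1,\qquad\operatorname{Re}(r^2\eta^2)\ge\tfrac12|r|^2|\eta|^2. \tag{4.2}$$

*Step 3: the maximum principle.* By periodicity, we may regard our functions as functions of $(x,z)\in\mathcal U\times(\mathbb C\setminus\{0\})$, where $z=e^{i\theta}$. They are not identically zero. Suppose that their common zero set has an irreducible component $Z$ of dimension $n$. Fix $y$ such that

$$Z_y=\{(r,z):(ra+y,z)\in Z\}$$

contains a point $(r_*,z_*)$. Locally, $Z_y$ is the zero set of one holomorphic function of two variables, so it has no isolated points.

Choose $r_1$ with $r_0<r_1<\operatorname{Re}r_*$, and put

$$H(r,z)=r^2\eta^2-L(r-r_1),\qquad\eta=\tfrac12(z+z^{-1})-1.$$

Here $L>0$ is so large that $\operatorname{Re}H(r_*,z_*)<0$. Consider $\operatorname{Re}H$ on $Z_y\cap\{\operatorname{Re}r\ge r_1\}$. By (4.2), it is positive where $\operatorname{Re}r=r_1$, and it tends to $+\infty$ as $|r|+|z|+|z|^{-1}\to\infty$. Its minimizers therefore form a nonempty compact set $M\subset\{\operatorname{Re}r>r_1\}$.

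By the maximum principle on analytic sets [10], $e^{-H}$ is constant on $Z_y$ near each point of $M$. So $M$ is open in $Z_y$. It is then a compact analytic subset of $\mathbb C^2$, and hence finite [10]. Its points are isolated in $Z_y$, a contradiction. ∎

**Proposition 4.2 (Prevalence of slim nodal sets).** *The real-analytic set*

$$\mathcal Z=\{(p,d)\in(X\setminus N)\times\mathbb S^{n-1}:\ v(p,d)=0\}$$

*has dimension at most $2n-3$. Moreover, there is a pluripolar set $E_2$ such that, for $d\in\mathbb S^{n-1}\setminus E_2$, the zero set of $v(\cdot,d)$ in $X\setminus N$ is slim.*

*Proof.* Fix orthonormal vectors $a,b$. Call $p\in X$ *coprime* if $v_p(x,\xi(\theta))$ and $v_p^*(x,\xi(\theta))$ are coprime over a polydisc centered at $\Pi(p)$ on which they are defined. By Theorem 2.4, this property does not depend on the polydisc and is locally constant in $p$. By Lemma 4.1, it holds at $s_K(ra)$ for large real $r$. Since $X$ is connected, every point is coprime, for every choice of $a,b$.

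Write $\mathcal Z$ as a countable union of connected real-analytic submanifolds, on each of which the projection to the sphere has constant rank [5]. Suppose that one of them, $\Sigma$, has dimension at least $2n-2$.

If every vector tangent to the sphere factor were tangent to $\Sigma$ at every point, then $\Sigma$ would contain an open piece of some $\{p\}\times\mathbb S^{n-1}$. This would give $p\in N$, which is excluded. Hence $\Sigma$ is a hypersurface, and there are $(p,a)\in\Sigma$ and a unit vector $b\perp a$ such that $(0,b)$ is transverse to $\Sigma$.

For these $a,b$, the implicit function theorem gives a real-valued analytic function $\theta(x)$ near $\Pi(p)$ with

$$v_p\big(x,\xi(\theta(x))\big)=0 .$$

All arguments are real, so the same identity holds for $v_p^*$. Both identities persist for complex $x$ near $\Pi(p)$. The graph of $\theta$ is thus an $n$-dimensional complex manifold of common zeros, and it does not lie over a proper analytic subset. This contradicts the coprimality of $p$ and proves the dimension bound.

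Let $E_2$ be the union of the projections of those submanifolds on which the rank is at most $n-2$. It is a countable union of real-analytic submanifolds of the sphere of dimension at most $n-2$, so it is pluripolar. On each remaining submanifold the projection is a submersion, and its fibers have dimension at most $(2n-3)-(n-1)=n-2$. ∎

The witness cannot be replaced by a local argument, because the other alternative in Theorem 2.4 does occur.

**Example 4.3 (Half-spaces).** A plane wave with $d_n>0$, reflected by the sound-soft half-space $\{x_n\ge0\}$, has total field

$$2i\,e^{ik(x_1d_1+\dots+x_{n-1}d_{n-1})}\sin(kd_nx_n).$$

Its nodal planes move with $d$. The half-space $\{x_n\ge-h\}$ produces the same field exactly when $kd_nh\in\pi\mathbb Z$. Thus each fixed $h>0$ is ruled out by almost every direction, but no direction rules out all $h>0$. Here the scattered field does not decay, and Step 2 above fails.

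## 5. Recovery from One Plane Wave

The open set $X\setminus N$ has countably many components, and they do not depend on the direction. Call a component $Y$ a *cell* if $\Pi$ is injective on $Y$ and $\Pi(Y)$ is bounded. We identify a cell with its image and apply Schiffer's eigenvalue argument [12, 18] to it.

**Lemma 5.1 (Resonant directions).** *Let $E_3$ be the set of $d\in\mathbb S^{n-1}$ such that $v(\cdot,d)|_Y\in H_0^1(Y)$ for some cell $Y$. Then $E_3$ is countable.*

*Proof.* Fix a cell $Y$. By Lemma 3.3 iii) and analytic continuation on $X$, the functions $v(\cdot,d)|_Y$ are linearly independent. Those in $H_0^1(Y)$ belong to the Dirichlet eigenspace of a bounded open set for the eigenvalue $k^2$. This space is finite-dimensional, so each cell contributes finitely many directions. ∎

**Theorem 5.2 (One-shot identification of scatterers).** *Let $n\ge2$ and $k>0$. For every scatterer $K\subset\mathbb R^n$, the set $\mathcal S_{\rm deg}(K)$ is pluripolar in $\mathcal Q$. In particular, it has surface measure zero, and it has Hausdorff dimension zero when $n=2$.*

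*Proof.* Let $d\in\mathbb S^{n-1}\setminus(E_1\cup E_2\cup E_3)$, and let $K'$ be a scatterer with the same far-field pattern as $K$ for the direction $d$. Write $G'=\mathbb R^n\setminus K'$ and $u'=u_{K'}(\cdot,d)$. Let $s:G'\to X$ be the section from Proposition 3.4. We show that $K'=K$.

*Step 1: in each component $Y$ of $X\setminus N$, the open set $s(G')\cap Y$ is either empty or of full measure. The same holds for $s_K(G)\cap Y$.*

For $\psi\in C_c^\infty(\mathbb R^n)$, the function $\psi u'$ is an $H^1$ limit of functions in $C_c^\infty(G')$. Transport these to $s(G')$ and extend them by zero to $X$. Passing to the limit gives

$$v(\cdot,d)\,\mathbf 1_{s(G')}\in H^1_{\rm loc}(X).$$

By Proposition 4.2 and (S3), the set $Y_d=\{p\in Y:v(p,d)\ne0\}$ is connected and has full measure in $Y$. Dividing by $v(\cdot,d)$ shows that $\mathbf 1_{s(G')}\in H^1_{\rm loc}(Y_d)$. By (S2), this indicator is a.e. constant. The argument for $s_K(G)$ is identical.

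*Step 2: $K'\subset K$.*

The connected set $s_K(G)$ misses $N$, so it lies in one component of $X\setminus N$. The set $s(G')$ meets this component, because $s=s_K$ outside a ball. By Step 1, for a.e. $x\in G$ we have $x\in G'$ and $s(x)=s_K(x)$. Hence $u'=u(\cdot,d)$ a.e. in $G$.

By (S1), $u(\cdot,d)$ vanishes q.e. on $K'\cap G$. Its zero set in $G$ is slim, so $K'\cap G$ has capacity zero. By Definition 3.1, $K'\cap G$ is empty. Thus $G\subset G'$, and $s=s_K$ on $G$ by continuity.

*Step 3: $|K\setminus K'|=0$.*

Suppose not. Since $N$ has measure zero, $s(K\setminus K')$ has positive measure in some component $Y$ of $X\setminus N$. This set is disjoint from $s_K(G)$. By Step 1, $s_K(G)$ misses $Y$, while $s(G')$ has full measure in $Y$. Therefore $\Omega=s^{-1}(Y)$ is an open subset of $K$, and $s(\Omega)$ has full measure in $Y$.

It follows that $\Pi(Y)\subset\overline\Omega$ is bounded. Also, $\Pi$ is injective on $Y$. Otherwise two disjoint open subsets of $Y$ would project homeomorphically onto the same ball, and the image of a section could not have full measure in both. So $Y$ is a cell, and $\Omega$ has full measure in $\Pi(Y)$.

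The bounded set $\Omega$ is a union of components of $G'\setminus s^{-1}(N)$. The function $u'$ vanishes on $s^{-1}(N)$ and q.e. on $K'$. Multiplying it by a cutoff equal to $1$ near $K$ and using (S1) and (S2), we obtain

$$u'\mathbf 1_\Omega\in H^1_0(\Omega)\subset H_0^1(\Pi(Y)).$$

This function equals $v(\cdot,d)|_Y$ a.e. Hence $d\in E_3$, a contradiction.

*Step 4: $K\subset K'$.*

By Steps 2 and 3, $G$ has full measure in $G'$. For every direction $d'$, the field $u(\cdot,d')$ therefore agrees a.e. in $G'$ with the Helmholtz solution $v(s(\cdot),d')$. Lemma 3.3 ii), applied to each ball in $G'$, gives $K\cap G'=\emptyset$.

We conclude that $\mathcal S_{\rm deg}(K)\subset E_1\cup E_2\cup E_3$, which is pluripolar. ∎

**Corollary 5.3 (Almost sure recovery from a limited aperture).** *Fix a scatterer $K$, a wave number $k>0$ and a nonempty open set $\Gamma\subset\mathbb S^{n-1}$. Draw $d$ from any probability distribution with a density on the sphere. With probability one, no other scatterer has a far-field pattern that agrees with $u_K^\infty(\cdot,d)$ on $\Gamma$.*

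*Proof.* Far-field patterns are real-analytic, so two that agree on $\Gamma$ agree everywhere. Now apply Theorem 5.2. ∎

## 6. Refined characterization of degenerate directions

The set $E_1$ is needed only to exclude competitors hidden inside $K$. Obstacles that protrude from $K$ are excluded for an open dense set of directions.

**Theorem 6.1 (Obstacles of known volume).** *For every scatterer $K$ and every $k>0$, there is a compact subanalytic set $E_0\subset\mathbb S^{n-1}$ of dimension at most $n-2$, hence finite if $n=2$, such that the following hold for $d\notin E_0$.*

*i) Every obstacle $K'$ with $u_{K'}^\infty(\cdot,d)=u_K^\infty(\cdot,d)$ is contained in $K$.*

*ii) If $K$ is an obstacle, then it is the only obstacle with this far-field pattern and volume at least $|K|$.*

*Proof.* As in [15], we use the Faber–Krahn inequality. Let $\delta$ be the volume of the ball whose first Dirichlet eigenvalue is $k^2$. Then $k^2$ is not a Dirichlet eigenvalue of any bounded open set of volume less than $\delta$.

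The scattered fields decay uniformly in $d$. Choose $R$ such that $K\subset B_R$ and $u(x,d)\ne0$ for all $|x|\ge R$ and all $d$. Since $G$ is connected, there is a connected finite union $U$ of open balls such that

$$\partial B_R\subset U,\qquad\overline U\subset G,\qquad|(G\cap B_R)\setminus U|<\delta.$$

The zeros of $u$ in $\overline U\times\mathbb S^{n-1}$ form a compact semianalytic set. By Proposition 4.2, it has dimension at most $2n-3$. By the fiber dimension theorem for subanalytic sets [14], the directions whose fiber has dimension at least $n-1$ form a subanalytic set of dimension at most $n-2$. Let $E_0$ be its closure, which is subanalytic of the same dimension.

Fix $d\notin E_0$ and put $O=\{x\in G:u(x,d)\ne0\}$. The zeros of $u(\cdot,d)$ in $U$ form a slim set, so $O\cap(U\cup\{|x|>R\})$ is connected. Any other component $\Omega$ of $O$ would lie in $(G\cap B_R)\setminus U$. By (S1) and (S2), $u(\cdot,d)$ would be a Dirichlet eigenfunction of $\Omega$, although $|\Omega|<\delta$. Hence $O$ is connected. It has full measure in $G$ by analyticity.

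Let $K'$ be as in i), and let $G_0$ be the unbounded component of $G\setminus K'$. By Rellich's lemma and analyticity, $u_{K'}(\cdot,d)=u(\cdot,d)$ in $G_0$. For $\psi\in C_c^\infty(G)$, we have $\psi u_{K'}(\cdot,d)\in H^1_0(G\setminus K')$. So (S2) gives $u(\cdot,d)\mathbf 1_{G_0}\in H^1_{\rm loc}(G)$. Dividing by $u(\cdot,d)$ on $O$ and using (S2) again, we find that $G_0$ has full measure in $G$.

Thus the interior of $K'$ does not meet $G$. Taking closures proves i). If $K$ is an obstacle and $|K'|\ge|K|$, then the open set $\operatorname{int}K\setminus K'$ has measure zero and is empty. This proves ii). ∎

## 7. Conclusions

At any fixed wave number, one plane wave from almost any direction determines a sound-soft scatterer among all scatterers. The exceptional set depends only on the true scatterer and the wave number, because it is defined through the true field alone. Two zero-one laws and a witness at infinity reduce the uncountable family of competitors to countably many eigenvalue problems.

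Our argument does not decide whether degenerate directions actually occur, or whether the pluripolar bound can be improved without knowledge of the volume. It gives no stability estimate. Sound-hard scatterers at a fixed frequency would need a further idea: for a ball, the normal derivative of the total field vanishes on every hyperplane through the center parallel to $d$, so the direct analogue of Proposition 4.2 is false.
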